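\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{alphCor}[alphThm]{Corollary}
\theoremstyle{definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{recollect}[thm]{Recollections}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\can}{\mathrm{can}}
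\newcommand{\tr}{\mathrm{tr}}
\newcommand{\on}{\;\mathrm{on}\;}

\title{Nil-terms and the Lichtenbaum--Quillen property detect regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that singularities are visible in arbitrarily high algebraic $K$-groups.
A noetherian ring which is $F$-finite modulo $p$ is regular at the primes containing $p$ if and only if the mod $p$ Nil-terms in its Bass--Heller--Swan decomposition vanish in large degrees.
This happens if and only if inverting $p$ in these local rings does not change their mod $p$ $K$-theory in large degrees.
In particular, a ring of finite type over $\bbZ$ is regular if and only if almost all of its higher Nil-groups vanish, if and only if its local rings have the Lichtenbaum--Quillen property at every prime.
In characteristic $p$ we obtain an asymptotic converse to the vanishing theorem of Geisser--Levine.
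\end{abstract}

\tableofcontents

\section{Introduction}

For a ring $A$, the Bass--Heller--Swan decomposition
\begin{equation}\label{eq:bhs}
K_n(A[s^{\pm1}]) \cong K_n(A)\oplus K_{n-1}(A)\oplus NK_n(A)\oplus NK_n(A)
\end{equation}
computes the $K$-theory of Laurent polynomials up to the Nil-terms $NK_n(A)=K_n(A[s])/K_n(A)$.
Quillen \cite{Qui73} showed that these vanish when $A$ is regular noetherian, and Kirstein--Kremer \cite{KK24} extended the decomposition and the vanishing theorem to mapping tori of stable categories.
Regularity also governs the $p$-adic part of $K$-theory.
By Geisser--Levine \cite{GL00}, the mod $p$ $K$-groups of a smooth $\bbF_p$-algebra vanish above its dimension.
Consequently, a regular arithmetic ring $A$ has the same mod $p$ $K$-groups as $A[1/p]$ in large degrees, and these are described by the Lichtenbaum--Quillen conjecture, now a theorem.

Whether regularity is necessary for these results has been studied from two sides.
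In low degrees, Vorst \cite{Vor79} conjectured that $K_{d+1}$-regularity implies regularity for algebras of dimension $d$ essentially of finite type over a field.
This was proved in characteristic zero by Corti\~nas--Haesemeyer--Weibel \cite{CHW08}, and for algebras of finite type over perfect fields by Kerz--Strunk--Tamme \cite{KST21}, following Geisser--Hesselholt \cite{GH12}.
Kerz--Strunk--Tamme also treat certain one-dimensional rings of mixed characteristic, and there are better bounds for complete intersections in characteristic zero \cite{HW25,She25}.
These arguments find an obstruction in a low degree and say nothing about the degrees beyond it.

In high degrees, there are computations for individual singularities, such as truncated polynomial algebras \cite{HM97b}, coordinate axes \cite{Hes07} and the rings $\bbZ/p^n$ \cite{AKN24}.
The general results concern linear invariants.
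Avramov--Vigu\'e-Poirrier \cite{AVP92} showed that a non-smooth algebra of finite type over a field has infinitely many nonzero Hochschild homology groups.
For algebras of finite type over $\bbQ$ this passes to Nil-terms by the formula of \cite{CHWW10}.
Bhatt--Mathew \cite{BM23} characterise regularity by a condition on prismatic cohomology in all weights.

The aim of this article is to prove a general nonvanishing theorem for $K$-theory itself in high degrees, in positive and in mixed characteristic.
No assumption is made on the type of the singularity or on the low degree $K$-groups, and resolution of singularities is not used.

\subsection*{Main results}

Fix a prime $p$.
An $\bbF_p$-algebra is \emph{$F$-finite} if its Frobenius is finite.
The ring $A/p$ is $F$-finite whenever $A$ is essentially of finite type over $\bbZ$, over $\bbZ_p$, or over a perfect field of characteristic $p$.

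\begin{alphThm}\label{thm:A}
Let $A$ be a noetherian ring such that $A/p$ is $F$-finite. The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $A_\fp$ is regular for every prime ideal $\fp$ containing $p$.
\item For every prime ideal $\fp$ containing $p$, the map $K_n(A_\fp;\bbZ/p)\to K_n(A_\fp[1/p];\bbZ/p)$ is bijective for all sufficiently large $n$.
\item $NK_n(A;\bbZ/p)=0$ for all sufficiently large $n$.
\end{enumerate}
\end{alphThm}

The new implications are those from (2) and (3) to (1).
They follow from a more precise local statement.
Let $V$ be the cofibre of the Adams self-map of $\sphere/p$, so that $V=\sphere/(p,v_1)$ for odd $p$ and $V=\sphere/(2,v_1^4)$ for $p=2$.

\begin{alphThm}\label{thm:B}
Let $A$ be a singular complete noetherian local ring of embedding dimension $q$, whose residue field $k$ has characteristic $p$ and satisfies $[k:k^p]=p^r<\infty$. Then
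\[
\pi_n(K(A)\otimes V)\neq0\qquad\text{and}\qquad\pi_{n+1}(NK(A)\otimes V)\neq0
\]
for all sufficiently large $n\equiv q+r \pmod 2$.
If $pA=0$, the same holds with $\sphere/p$ in place of $V$.
\end{alphThm}

As $V$ is finite, the large degrees in which $NK_n(A)$ is nonzero have gaps bounded in terms of $p$ alone.

\subsection*{Applications}

We say that a ring $B$ has the \emph{Lichtenbaum--Quillen property at $p$} if $K(B)/p\to L_{K(1)}K(B)/p$ is an isomorphism on homotopy groups in large degrees.
For arithmetic rings in which $p$ is invertible this holds regardless of singularities, see \cite{CM21}.
Taken over all primes, it turns out to characterise regularity.

\begin{alphCor}\label{cor:C}
For a ring $A$ of finite type over $\bbZ$, the following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $A$ is regular.
\item $NK_n(A)=0$ for all sufficiently large $n$.
\item Every local ring of $A$ has the Lichtenbaum--Quillen property at every prime.
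\end{enumerate}
\end{alphCor}

For isolated singularities there is no need to localise.

\begin{alphCor}\label{cor:D}
Let $S$ be a noetherian scheme with $S/p$ $F$-finite, whose singular points of characteristic $p$ form a nonempty finite set of closed points.
Then $K_n(S;\bbZ/p)\to K_n(S[1/p];\bbZ/p)$ fails to be bijective for infinitely many $n$.
If $S$ is an $\bbF_p$-scheme, then $K_n(S;\bbZ/p)\neq0$ for all large even $n$ or for all large odd $n$.
\end{alphCor}

We do not know whether condition (2) of Theorem~\ref{thm:A} can be tested on $A$ itself when the singularities are not isolated.
We also do not estimate the degree from which Theorem~\ref{thm:B} holds, so our results do not give Vorst's bound.

\subsection*{Outline of the proof}

Write $A=P/I$, where $P$ is regular with parameters $z_1,\dots,z_q$ and $I$ lies in the square of the maximal ideal, and assume for the moment that $A$ contains a perfect coefficient field.
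A minimal generator $f$ of $I$ gives classes $dz_1\cdots dz_q\,\gamma_j(f)$ in the Hochschild homology of the hypersurface $P/f$ which remain nonzero over $A$.
Classes of this kind underlie the theorem of Avramov--Vigu\'e-Poirrier.
Our task is to find their analogues in mixed characteristic and to lift them to topological cyclic homology, which agrees with $K$-theory in large degrees after tensoring with $V$.

Multiplication by the volume form is realised as the transfer for a torus action on the cyclotomic spectrum $\THH(P/f)$.
Its source is a relative $\THH$ in the style of \cite[\S11]{BMS19} and \cite{KN22}, with even homotopy groups.
Evenness gives lifts to $\TC^-$, and the obstruction to lifting further is the difference of the canonical map and the Frobenius.
We filter $\THH(P/f)$ by the number of occurrences of $f$ and split the obstruction in two.
The part of high weight is removed using the canonical map, and the part of low weight using the Segal conjecture for $P$.
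This division of labour is familiar from the computation for truncated polynomial algebras \cite{HM97b,Spe20}.
Here there is no grading, and the transfer is what makes the splitting possible.
Finally, we construct a map out of $\THH(A)$ which detects the original class and kills both corrections.

\subsection*{Structure of the article}

Section~\ref{sec:recollections} collects the results on $K$-theory and cyclotomic spectra which we use.
Theorem~\ref{thm:B} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:A} is deduced from it in Section~\ref{sec:regularity}.
Section~\ref{sec:applications} contains the corollaries and a consequence for twisted Nil-terms.

\subsection*{Conventions}

\begin{itemize}
\item Rings are commutative, tensor products are derived, and $K$ is nonconnective $K$-theory.
\item A spectrum is \emph{bounded} if its homotopy groups vanish in large positive degrees, and \emph{even} if they vanish in odd degrees.
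\item $K(S\on p)$ is the fibre of $K(S)\to K(S[1/p])$. We use similar notation for other supports and for $NK$.
\item $\THH$, $\HH$ and $\TC$, as well as tensor products and colimits of their modules, are implicitly $p$-completed.
\end{itemize}

\section{Recollections on K-theory in large degrees}\label{sec:recollections}

\begin{notation}[Coefficients]
From now on $(\Lambda,V)$ denotes one of two pairs.
Either $\Lambda=\bbZ$ and $V$ is the cofibre of the Adams self-map of $\sphere/p$, or $\Lambda=\bbF_p$ and $V=\sphere/p$.
In both cases $V$ is built from finitely many shifts of $\sphere/p$, and its bottom cell $\iota\colon\sphere\to V$ is nonzero in mod $p$ homology.
Moreover, $L_1M\otimes V=0$ for every $K(\Lambda)$-module $M$, where $L_1$ denotes $KU$-localisation.
In the first case this holds because $KU\otimes V=0$, and in the second because $K(\bbF_p)/p\simeq\bbF_p$.
\end{notation}

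\begin{recollect}\label{rec:inputs}
We use the following theorems.
\begin{enumerate}[label=(\alph*)]
\item If $\kappa$ is a field of characteristic $p$ with $[\kappa:\kappa^p]=p^r$, then $K_n(\kappa;\bbZ/p)=0$ for $n>r$ \cite{GL00}.
\item Let $B$ be noetherian of finite dimension. Suppose that the virtual mod $p$ cohomological dimensions of its residue fields of characteristic $\neq p$, and the $p$-ranks of its residue fields of characteristic $p$, are uniformly bounded. Then
$K(B)\to L_1K(B)\times_{L_1\TC(B)}\TC(B)$
is an isomorphism on mod $p$ homotopy groups in large degrees \cite[Theorem 1.2]{CM21}.
\item If $B$ is a complete noetherian local domain of characteristic zero, whose residue field has characteristic $p$ and $p$-rank $r$, then its fraction field has mod $p$ cohomological dimension at most $\dim B+r+1$ \cite{GO08}.
\item (Segal conjecture.) If $B$ is regular noetherian and $B/p$ is $F$-finite, then the cyclotomic Frobenius $\THH(B)\to\THH(B)^{tC_p}$ has bounded fibre \cite[\S5]{Mat22}; see also \cite{BM23}.
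\item For a multiplicative set $W\subseteq B$, the group $NK_n(W^{-1}B)$ is a filtered colimit of copies of $NK_n(B)$ \cite{Vor79}, \cite[V.8]{Wei13}. The groups $NK_n(B[1/p])$ are uniquely $p$-divisible \cite{Wei81}.
\item An $F$-finite noetherian ring is excellent of finite dimension \cite{Kun76}.
\end{enumerate}
\end{recollect}

\begin{lem}\label{lem:devissage}
Let $S$ be a noetherian scheme which is regular at its points of characteristic $p$ and such that $S/p$ is $F$-finite.
Then $K(S\on p)/p$ is bounded and $NK(S\on p)=0$.
\end{lem}

\begin{proof}
D\'evissage identifies $K(S\on p)$ with $G(S/p)$, and similarly for $\mathbb{A}^1_S$.
The second claim is thus the homotopy invariance of $G$-theory.
The coniveau filtration of $G(S/p)$ is finite, and its layers are sums of $K$-theory spectra of fields of bounded $p$-rank.
The first claim follows from \ref{rec:inputs}(a).
\end{proof}

\begin{prop}\label{prop:bounded}
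Let $B$ be $\Lambda$, or a complete noetherian local $\Lambda$-algebra with $F$-finite residue field of characteristic $p$, or the ring of Laurent polynomials in one variable over such an algebra.
Then $K(B[1/p])\otimes V$ and the fibre of $K(B)\otimes V\to\TC(B)\otimes V$ are bounded.
If $B$ is regular, then $K(B)\otimes V$ and $\TC(B)\otimes V$ are bounded.
\end{prop}

\begin{proof}
By \ref{rec:inputs}(c) and $F$-finiteness, \ref{rec:inputs}(b) applies to $B$ and to $B[1/p]$.
The $L_1$-local terms vanish after tensoring with $V$, and $\TC(B[1/p])=0$.
This proves the first statement.
The second follows from the first and Lemma~\ref{lem:devissage}.
\end{proof}

\begin{recollect}[Cyclotomic spectra]
For a bounded below $p$-complete spectrum $X$ with $S^1$-action, write $\TC^-(X)=X^{hS^1}$ and $\TP(X)=X^{tS^1}\simeq(X^{tC_p})^{hS^1}$.
If $X$ is cyclotomic, then $\TC(X)$ is the fibre of
\[
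\can-\varphi\colon\TC^-(X)\longrightarrow\TP(X),
\]
see \cite{NS18}.
If $X$ is even, then so are $\TC^-(X)$ and $\TP(X)$, and $\pi_*\TC^-(X)\to\pi_*X$ is onto.
If $X$ is in addition a ring, there is an orientation $t\in\pi_{-2}\TC^-(X)$, which maps to zero in $\pi_{-2}X$ and to a unit in $\pi_*\TP(X)$.

The functor $\TC$ is right adjoint to the functor giving a spectrum the trivial cyclotomic structure.
The cyclotomic trace therefore makes $\THH(\Lambda)$ an algebra over the trivial cyclotomic spectrum $K(\Lambda)$.
\end{recollect}

\begin{lem}\label{lem:nilpotent}
There is an integer $\ell\geq1$ with the following property.
For every connective cyclotomic $\mathbb{E}_\infty$-algebra $Y$ over $\THH(\Lambda)$ and every $t\in\pi_{-2}\TC^-(Y)$, the element $\varphi(t)^\ell$ annihilates $\pi_*(\TP(Y)\otimes V)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:bounded}, the $K(\Lambda)$-module $K(\Lambda)\otimes V$ has finitely many nonzero homotopy groups, each killed by a power of $p$.
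It thus has a finite filtration, say with $\ell$ layers, whose layers are $\bbF_p$-modules.
Hence $\TP(Y)\otimes V=\TP(Y\otimes V)$ has a filtration by $\TP(Y)$-modules whose $\ell$ layers are modules over $\TP(Y')$, where $Y'=Y\otimes_{K(\Lambda)}\bbF_p$.

It suffices to see that $\varphi(t)$ vanishes in $\pi_{-2}\TP(Y')$.
Let $t_0\in\pi_{-2}\TC^-(\bbF_p)$ be the generator for the trivial cyclotomic spectrum $\bbF_p$.
The cofibre of $t_0$ on $\TC^-(Y')$ is the connective spectrum $Y'$, so $t$ becomes a multiple of $t_0$.
But $\varphi(t_0)=0$; see \cite[Lemmas 2.10 and 2.11]{CMM21} for both facts.
\end{proof}

\section{The main theorem}\label{sec:main}

Throughout this section, $A$ is a $\Lambda$-algebra as in Theorem~\ref{thm:B}, and $N=q+r$.

\subsection{The weight filtration of a hypersurface}

\begin{cons}[The ambient ring]\label{cons:ambient}
Choose a Cohen ring $C$ of $k$ and a surjection $C[[z_1,\dots,z_q]]\to A$ sending the $z_i$ to minimal generators of the maximal ideal.
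Its kernel contains an element $p-h$ with $h\in(z_1,\dots,z_q)$, where we take $h=0$ if $pA=0$.
The $\Lambda$-algebra
\[
P=C[[z_1,\dots,z_q]]/(p-h)
\]
is regular, and the $z_i$ form a regular sequence generating its maximal ideal $\fm$.
We have $A=P/I$ with $I\subseteq\fm^2$, and $I\neq0$ because $A$ is singular.
Fix an element $f\in I\setminus\fm I$.
It is a nonzerodivisor.

Let $g_1,\dots,g_N$ be the units $1+z_1,\dots,1+z_q$ together with lifts $b_1,\dots,b_r\in C$ of a $p$-basis of $k$.
They form a $p$-basis of $k[[z_1,\dots,z_q]]$, so the cotangent complex of $C[[z_1,\dots,z_q]]$ over $\bbZ[g^{\pm1}]$ vanishes modulo $p$.
The $p$-completed cotangent complex of $P$ over $\bbZ[g^{\pm1}]$ is therefore $\Sigma P$.
\end{cons}

To treat $K$-theory and Nil-terms at once, let $Q$ denote either $P$ or $P[s^{\pm1}]$.
In the first case put $L=N$, and in the second put $L=N+1$ and $g_L=s$.
We write $X=\THH(Q/f)$.

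\begin{cons}[Weight filtration]\label{cons:weight}
Consider the filtered ring $Q\to Q/f=Q/f=\cdots$ with $Q$ in weight zero.
Its topological Hochschild homology is a sequence
\[
\THH(Q)=X_0\to X_1\to X_2\to\cdots
\]
of $\THH(Q)$-modules with $S^1$-action and colimit $X$.
It comes with Frobenius maps $X_m\to X_{pm}^{tC_p}$ compatible with that of $X$.
Explicitly, $X_m$ is the weight $m$ part of $\THH$ of the Rees algebra $Q\oplus\bigoplus_{m\geq1}(Q/f)w^m$ relative to $\sphere[w]$; see \cite[\S3, Appendix A]{AMMN22} for the formalism.

The associated graded ring is the trivial square-zero extension $Q\oplus\Sigma Q=Q\otimes\Sigma^\infty\Pi$, where $\Pi=S^0\vee S^1$ is the pointed monoid with $S^1$ square-zero of weight one.
Hence, compatibly with the Frobenius,
\begin{equation}\label{eq:graded}
X_m/X_{m-1}\simeq\THH(Q)\otimes B_m,\qquad B_m=S^1_+\wedge_{C_m}\bigl(S^{\mathbb{R}[C_m]-1}\wedge S^{\mathbb{R}[C_m]}\bigr)
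\end{equation}
for $m\geq1$, where $B_m$ is the weight $m$ part of the cyclic bar construction of $\Pi$.
This is a finite pointed $S^1$-complex whose suspension spectrum has one cell in each of the dimensions $2m-1$ and $2m$.
Its $C_p$-fixed points are trivial if $p\nmid m$, and the Frobenius comes from a homeomorphism $B_m\cong(B_{pm})^{C_p}$; see \cite[\S7]{HM97a} and \cite{Spe20}.
In particular, $X_m$ is built from free $\THH(Q)$-modules on cells of dimension at most $2m$, and $X/X_m$ is $(2m+1)$-connective.
\end{cons}

\begin{lem}\label{lem:low}
There is a constant $c$ such that for all $m\geq0$ and $n>2m+c$, the map
\[
\can-\varphi\colon\pi_n(\TC^-(X_m)\otimes V)\longrightarrow\pi_n(\TP(X_{pm})\otimes V)
\]
is surjective.
\end{lem}

\begin{proof}
We show that the cofibre of the underlying map of spectra has no homotopy above degree $2m+c$.
For $m=0$ the cofibre is $\Sigma\TC(Q)\otimes V$, which is bounded by Proposition~\ref{prop:bounded}.
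By induction it suffices, for $m\geq1$, to prove such a bound for the induced map
\begin{equation}\label{eq:layer}
\TC^-(X_m/X_{m-1})\longrightarrow\TP(X_{pm}/X_{pm-p}),
\end{equation}
with a constant independent of $m$.

Tensoring with a finite free pointed $C_p$-complex kills the Tate construction.
By \eqref{eq:graded}, we get $(X_a/X_{a-1})^{tC_p}=0$ for $p\nmid a$, and
\[
(X_{pm}/X_{pm-p})^{tC_p}\simeq(\THH(Q)\otimes B_{pm})^{tC_p}\simeq\THH(Q)^{tC_p}\otimes B_m .
\]
The canonical map contributes zero to \eqref{eq:layer}.
For $m\geq2$ this is because $m\leq pm-p$, and for $m=1$ it is because $\TP(X_1/X_0)=0$.
Up to sign, \eqref{eq:layer} is thus obtained by taking homotopy fixed points of
\[
\varphi\otimes\mathrm{id}\colon\THH(Q)\otimes B_m\longrightarrow\THH(Q)^{tC_p}\otimes B_m .
\]
By the Segal conjecture \ref{rec:inputs}(d), the cofibre of this map has no homotopy above degree $2m+c'$ for a constant $c'$.
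Homotopy fixed points preserve this bound, and tensoring with $V$ changes it by a constant.
\end{proof}

\subsection{The transfer}

\begin{cons}[Transfer]\label{cons:transfer}
Let $T=B\bbZ^L$, a torus of dimension $L$, and write $\sphere[g^{\pm1}]=\sphere[\bbZ^L]$.
Then $\THH(\sphere[g^{\pm1}])$ is the suspension spectrum of the free loop space $\bbZ^L\times T$ of $T$.
The constant loops give a map $\sphere[T]\to\THH(\sphere[g^{\pm1}])$ of cyclotomic $\mathbb{E}_\infty$-rings, where the source has the trivial structure \cite[\S IV.3]{NS18}.
Through the units $g_i$, every $\THH(Q)$-module $M$ becomes an $\sphere[T]$-module, and we put $M_{hT}=M\otimes_{\sphere[T]}\sphere$.

The dualising spectrum of $T$ is $\Sigma^L\sphere$ with trivial action \cite{Kle01}.
This gives an $\sphere[T]$-linear map $\Sigma^L\sphere\to\sphere[T]$ inducing the fundamental class in homology.
Tensoring with it defines the natural \emph{transfer}
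\[
\tr\colon\Sigma^LM_{hT}\longrightarrow M .
\]
We write $Y=X_{hT}$ and $Y_m=(X_m)_{hT}$.
Then $Y$ is a cyclotomic $\mathbb{E}_\infty$-algebra over $\THH(\Lambda)$, and $\tr\colon\Sigma^LY\to X$ is a map of cyclotomic spectra.
It is compatible with the $S^1$-equivariant maps $\tr\colon\Sigma^LY_m\to X_m$.
The underlying ring spectrum of $Y_0$ is the relative theory $\THH(Q/\sphere[g^{\pm1}])$.
\end{cons}

The next lemma is a version of relative B\"okstedt periodicity; compare \cite[\S11]{BMS19} and \cite{KN22}.

\begin{lem}\label{lem:periodicity}
For $Q=P$ we have $\pi_*Y_0=P[u]$ with $|u|=2$.
Moreover, $Y_0\otimes_Pk\simeq\THH(k/\sphere[b^{\pm1}])$ has homotopy ring $k[u]$, where $u$ is the image of the generator of $\pi_2\THH(\bbF_p)$.
\end{lem}

\begin{proof}
Base change along $g_1,\dots,g_q\mapsto1$ turns $P$ into $k$, which gives the equivalence in the second statement.
We have $\pi_*\THH(\bbF_p)=\bbF_p[u]$ by \cite{Bok85}.
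The cofibre of $u$ on $\THH(k/\sphere[b^{\pm1}])$ is $\HH(k/\bbF_p[b^{\pm1}])=k$, so the homotopy ring is $k[u]$.

By Construction~\ref{cons:ambient} and the Hochschild--Kostant--Rosenberg filtration, the homotopy groups of $Y_0\otimes_{\THH(\bbZ)}\bbZ=\HH(P/\bbZ[g^{\pm1}])$ are finitely generated $P$-modules.
The positive homotopy groups of $\THH(\bbZ)$ are finite, so those of $Y_0$ are finitely generated over $P$ as well.
Hence $Y_0$ has a minimal free resolution over $P$.
This resolution has one generator in each even nonnegative degree and none in odd degrees, so its differential vanishes.
Any lift of $u$ to $\pi_2Y_0$ is then a polynomial generator.
\end{proof}

\begin{lem}\label{lem:even}
The spectra $Y_m$ and $Y$ are even.
For $Q=P$, the map $Y\to\HH((P/f)/P)$ is surjective on homotopy groups.
\end{lem}

\begin{proof}
Let $Q=P$.
The filtered $P$-algebra of Construction~\ref{cons:weight} is represented by the Koszul complex $P[\varepsilon]$, where $\varepsilon$ has degree and weight one and $\partial\varepsilon=f$.
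Hence $Y_m\otimes_{Y_0}P=X_m\otimes_{\THH(P)}P$ is the part of weight at most $m$ of its normalised Hochschild complex.
It has a basis consisting of
\[
\gamma_a=1\otimes\varepsilon^{\otimes a}\quad(0\leq a\leq m)\qquad\text{and}\qquad\varepsilon\gamma_a\quad(0\leq a<m),
\]
in degrees $2a$ and $2a+1$, with $\partial\gamma_a=0$ and $\partial(\varepsilon\gamma_a)=f\gamma_a$.
As $f$ is a nonzerodivisor, this complex is even.
By Lemma~\ref{lem:periodicity} it is the cofibre of $u$ on the connective spectrum $Y_m$.
Induction on the degree shows that $Y_m$ is even, that its homotopy groups are finitely generated over $P$, and that they surject onto those of the cofibre.
Since $Y/Y_m$ is $(2m+1)$-connective, the same holds for $Y$.

For $Q=P[s^{\pm1}]$, the spectra in question are the $p$-completions of $Y_m[s^{\pm1}]$ and $Y[s^{\pm1}]$.
They are even because finitely generated $P$-modules have bounded $p$-power torsion.
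\end{proof}

\subsection{Lifting to topological cyclic homology}

We can now lift transferred classes to $\TC$, up to an error of small weight.
Let $\ell$ be as in Lemma~\ref{lem:nilpotent}.

\begin{prop}\label{prop:lifting}
Let $i$ be sufficiently large, and put $n=2i+L$ and $m=\lceil(i+\ell)/p\rceil$.
For every $x\in\pi_{2i}Y$ there is a class in $\pi_n(\TC(Q/f)\otimes V)$ whose image in $\pi_n(X\otimes V)$ agrees with $\tr(x)\otimes\iota$ modulo the image of $\pi_n(X_m\otimes V)$.
\end{prop}

\begin{proof}
Since $Y$ is even, $x$ lifts to a class $\tilde x\in\pi_{2i}\TC^-(Y)$, and there is an orientation $t\in\pi_{-2}\TC^-(Y)$.
Put $M=i+\ell$.
We first decompose the obstruction as
\begin{equation}\label{eq:split}
(\can-\varphi)(\tilde x)=\can(t^\ell a)+z,
\end{equation}
where $a\in\pi_{2M}\TC^-(Y)$ and $z$ is the image of a class in $\pi_{2i}\TP(Y_M)$.

The map $\tau_{<2M}Y_M\to\tau_{<2M}Y$ is an equivalence, and $\TP(\tau_{\geq2M}Y_M)$ is even by Lemma~\ref{lem:even}.
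Hence $\pi_{2i}\TP(Y_M)\to\pi_{2i}\TP(\tau_{<2M}Y)$ is onto.
We may therefore choose $z$ such that $(\can-\varphi)(\tilde x)-z$ comes from $\pi_{2i}\TP(\tau_{\geq2M}Y)$.
This group equals $t^\ell\cdot\pi_{2M}\TP(\tau_{\geq2M}Y)$, as $t$ is invertible in $\TP(Y)$.
The canonical map of $\tau_{\geq2M}Y$ is bijective on $\pi_{2M}$, since its fibre $\Sigma(\tau_{\geq2M}Y)_{hS^1}$ is $(2M+1)$-connective.
This proves \eqref{eq:split}.

Now tensor all classes with $\iota$.
By Lemma~\ref{lem:nilpotent}, the class $\varphi(t^\ell a)=\varphi(t)^\ell\varphi(a)$ becomes zero, so
\[
(\can-\varphi)(\tilde x-t^\ell a)=z\quad\text{in }\pi_{2i}(\TP(Y)\otimes V).
\]
The transfer commutes with $\can$ and $\varphi$, and $\tr(z)$ comes from $\pi_n(\TP(X_{pm})\otimes V)$ because $M\leq pm$.
We have $2m\leq i+\ell+2$, so $n>2m+c$ for large $i$.
Lemma~\ref{lem:low} then provides a class $e\in\pi_n(\TC^-(X_m)\otimes V)$ whose image in $\pi_n(\TC^-(X)\otimes V)$, also denoted by $e$, satisfies $(\can-\varphi)(e)=\tr(z)$.
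The class
\[
\tr(\tilde x-t^\ell a)-e\in\pi_n(\TC^-(X)\otimes V)
\]
is killed by $\can-\varphi$, so it lifts to $\TC(Q/f)\otimes V$.
Its image in $\pi_n(X\otimes V)$ has the required form, since $t$ maps to zero in $\pi_*Y$.
\end{proof}

\subsection{Detecting the classes}

In this subsection $Q=P$.
For a quotient $B$ of $P$ we consider the $\mathbb{E}_\infty$-$k$-algebras
\[
\cZ(B)=\THH(B)\otimes_Bk\qquad\text{and}\qquad\cZ(B/P)=\cZ(B)\otimes_{\cZ(P)}k=\HH(B/P)\otimes_Bk .
\]
We will show that the volume form and the divided powers of $f$ survive separately, and then combine the two statements using a comultiplication.
Recall from Lemma~\ref{lem:periodicity} that $\pi_*\cZ(P)_{hT}=k[u]$.

\begin{lem}\label{lem:omega}
The class $\omega=\tr(u^{p-1})\in\pi_{2p-2+N}\cZ(P)$ is nonzero.
\end{lem}

\begin{proof}
By B\"okstedt's calculation \cite{Bok85}, there is a class in $\pi_{2p}(\THH(\bbZ)\otimes_\bbZ\bbF_p)$ which maps to $u^p\in\pi_{2p}\THH(\bbF_p)$.
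Let $\mu\in\pi_{2p}\cZ(P)$ be its image, and let $D$ be the cofibre of multiplication by $\mu$ on $\cZ(P)$.
Then $D$ is a $k[T]$-module with $\pi_*D_{hT}=k[u]/u^p$.

The Postnikov filtration of $k[T]$ induces a finite filtration of $D$ with layers $\Sigma^aD_{hT}\otimes_kH_a(T;k)$ for $0\leq a\leq N$.
The inclusion of the layer with $a=N$ is the transfer.
The other layers have no homotopy above degree $2p-3+N$.
Hence $\tr\colon\pi_{2p-2}D_{hT}\to\pi_{2p-2+N}D$ is injective, and the image of $\omega$ in $\pi_*D$ is nonzero.
\end{proof}

\begin{lem}\label{lem:retraction}
The map $\cZ(P)\to\cZ(A)$ has a $\cZ(P)$-linear retraction $\sigma$.
\end{lem}

\begin{proof}
Since $I\subseteq\fm^2$, it suffices to treat $A=P/\fm^2$.
Let $\sphere[z]=\sphere[\mathbb{N}^q]$, and let $\sphere[z]/(z)^2$ be the monoid algebra of the pointed monoid $\{0,1,z_1,\dots,z_q\}$ with $z_iz_j=0$.
The $z_i$ form a regular sequence, so $P/\fm^2\simeq P\otimes_{\sphere[z]}\sphere[z]/(z)^2$.
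Therefore
\[
\cZ(P/\fm^2)\simeq\cZ(P)\otimes_EE',\qquad E=k\otimes_{k[z]}k,\quad E'=k\otimes_{k[z]/(z)^2}k .
\]
On homotopy groups, $E\to E'$ is the antisymmetrisation map from the exterior algebra on $z_1,\dots,z_q$ to the shuffle algebra on the same generators.
This is an injection of connected Hopf algebras, so $\pi_*E'$ is free over $\pi_*E$ on a basis containing $1$ \cite[Theorem 4.4]{MM65}.
Thus $E\to E'$ splits as a map of $E$-modules, and base change gives the retraction.
\end{proof}

\begin{lem}\label{lem:gamma}
For every $j\geq0$, the image of $\gamma_j\in\pi_{2j}\HH((P/f)/P)$ in $\pi_{2j}\cZ(A/P)$ is nonzero.
\end{lem}

\begin{proof}
For a quotient $B$ of $P$ we have $\cZ(B/P)\simeq k\otimes_{B\otimes_Pk}k$.
The $k$-algebra $\tau_{\leq1}(A\otimes_Pk)$ is the trivial square-zero extension $k\oplus\Sigma(I/\fm I)$.
The map from $(P/f)\otimes_Pk\simeq k\oplus\Sigma k$ sends the generator of $\pi_1$ to the class of $f$, which is nonzero.
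So $(P/f)\otimes_Pk\to A\otimes_Pk$ has a retraction as a map of $k$-algebras, and $\cZ((P/f)/P)$ is a retract of $\cZ(A/P)$.
Finally, the complex in the proof of Lemma~\ref{lem:even} shows that $\HH((P/f)/P)$ is the free $P/f$-module on the $\gamma_j$.
\end{proof}

\begin{prop}\label{prop:detection}
For every $j\geq0$ there are a $\THH(P)$-linear map $\rho\colon\THH(A)\to\Sigma^{2j}\cZ(P)$ and a class $x\in\pi_{2j+2p-2}Y$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The composite $X_m\to X\to\THH(A)\to\Sigma^{2j}\cZ(P)$ is null for $m<j$.
\item The image of $\tr(x)\in\pi_*X$ under $\rho$ is $\omega$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:gamma} there is a $k$-linear map $\lambda\colon\cZ(A/P)\to\Sigma^{2j}k$ with $\lambda(\gamma_j)=1$.
The $\mathbb{E}_\infty$-ring $\THH(A)$ is the tensor of $A$ with $S^1$, so the pinch map of the circle induces a natural counital comultiplication $\cZ(A)\to\cZ(A)\otimes_k\cZ(A)$.
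Projecting the second factor gives a map of algebras
\[
\Delta\colon\cZ(A)\longrightarrow\cZ(A)\otimes_k\cZ(A/P).
\]
By naturality in $A$ and counitality, $\Delta$ is $\cZ(P)$-linear, where $\cZ(P)$ acts on the first factor of the target.
Define $\rho$ to be the composite of $\THH(A)\to\cZ(A)$ with $(\sigma\otimes\lambda)\circ\Delta$.

The target of $\rho$ is $2j$-connective, and $X_m$ is built from $\THH(P)$-cells of dimension at most $2m$.
This proves (1).

For (2), pass to homotopy orbits to obtain a $Y_0$-linear map $\rho_{hT}\colon Y\to\Sigma^{2j}\cZ(P)_{hT}$.
By Lemma~\ref{lem:even}, $\gamma_j$ lifts to a class $\tilde\gamma\in\pi_{2j}Y$.
We can compute $\rho_{hT}(\tilde\gamma)\in\pi_0\cZ(P)_{hT}=k$ after base change along $Y_0\to P$.
Under this base change, $\Delta$ becomes the comultiplication of $\cZ(A/P)$, and $\sigma$ becomes a unital $k$-linear map $\cZ(A/P)\to k$, which is necessarily the counit on homotopy groups.
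Thus $\rho_{hT}(\tilde\gamma)=\lambda(\gamma_j)=1$.
Put $x=u^{p-1}\tilde\gamma$.
Naturality of the transfer gives $\rho(\tr(x))=\tr(u^{p-1})=\omega$.
\end{proof}

\subsection{Nonvanishing}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $j$ be large, and put $i=j+p-1$ and $n=2i+N$.
Every large integer congruent to $q+r$ modulo $2$ arises as such an $n$.
The integer $m=\lceil(i+\ell)/p\rceil$ is then smaller than $j$.
Let $\rho$ and $x$ be as in Proposition~\ref{prop:detection}.

First take $Q=P$.
Proposition~\ref{prop:lifting} yields a class in $\pi_n(\TC(P/f)\otimes V)$.
Its image in $\pi_n(\TC(A)\otimes V)$ comes from $K(A)\otimes V$ by Proposition~\ref{prop:bounded}.
By Proposition~\ref{prop:detection}, the composite
\[
K(A)\otimes V\longrightarrow\THH(A)\otimes V\xrightarrow{\ \rho\ }\Sigma^{2j}\cZ(P)\otimes V
\]
sends this class to $\omega\otimes\iota$.
This is nonzero by Lemma~\ref{lem:omega}, because $\cZ(P)$ is an $\bbF_p$-module and $\iota$ is nonzero in mod $p$ homology.

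Now take $Q=P[s^{\pm1}]$.
The weight filtration is obtained from the previous one by tensoring with $\THH(\sphere[s^{\pm1}])=\bigoplus_{a\in\bbZ}\Sigma^\infty_+S^1$, where $a$ is the degree of a free loop.
The transfer is the tensor product of the transfers for the two factors.
Combining $\rho$ with the projection to the summand $a=1$ gives
\[
\rho'\colon\THH(A[s^{\pm1}])\longrightarrow\Sigma^{2j}\cZ(P)\otimes\Sigma^\infty_+S^1 .
\]
This map is null on $X_m$ and sends $\tr(xs)$ to the nonzero class $\omega\otimes[S^1]$.
Applying Propositions~\ref{prop:lifting} and~\ref{prop:bounded} to $xs$, we obtain a class in $\pi_{n+1}(K(A[s^{\pm1}])\otimes V)$ on which $\rho'$ is nonzero.

The trace of the assembly map $K(A)\otimes\Sigma^\infty_+S^1\to K(A[s^{\pm1}])$ lands in the summand $a=0$, which $\rho'$ kills.
Our class is therefore nonzero in the cofibre of the assembly map.
By the Bass--Heller--Swan decomposition, this cofibre is $NK(A)\oplus NK(A)$.
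\end{proof}

\section{Regularity}\label{sec:regularity}

To pass from complete rings to general ones, we use excision at a minimal singular prime.

\begin{prop}\label{prop:isolated}
Let $(B,\fm)$ be a singular noetherian local $\Lambda$-algebra with $p\in\fm$ and $B/p$ $F$-finite.
Suppose that $B$ is regular at all nonmaximal primes containing $p$.
Then each of the spectra
\[
K(B\on\fm)\otimes V,\qquad K(B\on p)\otimes V,\qquad NK(B)\otimes V
\]
has nonzero homotopy in all large degrees of some parity.
\end{prop}

\begin{proof}
Let $\hat B$ be the completion of $B$, and let $U$ and $\hat U$ be the punctured spectra.
The formal fibres of $B$ over primes containing $p$ are those of $B/p$, so they are regular by \ref{rec:inputs}(f).
Hence both $U$ and $\hat U$ satisfy the assumptions of Lemma~\ref{lem:devissage}.
Consider the maps
\[
K(B\on p)\longleftarrow K(B\on\fm)\xrightarrow{\ \simeq\ }K(\hat B\on\fm)\longrightarrow K(\hat B\on p)\longrightarrow K(\hat B).
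\]
The equivalence is the excision theorem of Thomason--Trobaugh \cite[2.6.3, 7.1]{TT90}.
The other maps have cofibres $K(U\on p)$, $K(\hat U\on p)$ and $K(\hat B[1/p])$.
These are bounded after tensoring with $V$, by Lemma~\ref{lem:devissage} and Proposition~\ref{prop:bounded}.
Thus all five spectra have the same $V$-homotopy groups in large degrees.

The analogous maps for $NK$, together with $NK(B\on p)\to NK(B)$, are equivalences modulo $p$, by Lemma~\ref{lem:devissage} and \ref{rec:inputs}(e).
So $NK(B)\otimes V\simeq NK(\hat B)\otimes V$.
As $\hat B$ is singular, the claims follow from Theorem~\ref{thm:B}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If (1) holds, then Lemma~\ref{lem:devissage} gives (2).
Together with \ref{rec:inputs}(e) it also gives $NK(A)/p\simeq NK(A\on p)/p=0$, hence (3).

Suppose that (1) fails, and let $\fp$ be minimal among the singular primes containing $p$.
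Proposition~\ref{prop:isolated} applies to $B=A_\fp$ with $\Lambda=\bbZ$.
Since $V$ is built from finitely many shifts of $\sphere/p$, neither $K(B\on p)/p$ nor $NK(B)/p$ is bounded.
The first statement contradicts (2).
If (3) held, multiplication by $p$ would be bijective on $NK_n(A)$ for large $n$.
By \ref{rec:inputs}(e) the same would be true of $NK_n(B)$, contradicting the second statement.
\end{proof}

\section{Applications and Examples}\label{sec:applications}

\subsection{Arithmetic schemes}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Quillen's theorem shows that (1) implies (2).
A singular ring of finite type over $\bbZ$ is singular at some maximal ideal, whose residue field has positive characteristic $p$.
So (2) implies (1) by Theorem~\ref{thm:A}.

Let $B$ be a local ring of $A$, let $p$ be a prime, and take $\Lambda=\bbZ$.
Since $L_{K(1)}K(B)/p$ is obtained from $K(B)/p$ by inverting the Adams self-map, $B$ has the Lichtenbaum--Quillen property at $p$ if and only if $K(B)\otimes V$ is bounded.
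The residue fields of $B$ are finitely generated of bounded transcendence degree, so $K(B[1/p])\otimes V$ is bounded by \ref{rec:inputs}(b).
The property is therefore equivalent to the boundedness of $K(B\on p)\otimes V$.
It holds for regular $B$ by Lemma~\ref{lem:devissage}.
If $A$ is singular, choose $p$ as above and a prime ideal $\fp$ minimal among the singular primes containing $p$.
Then the property fails for $A_\fp$ by Proposition~\ref{prop:isolated}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Let $W$ be the set of singular points of characteristic $p$.
Localisation and excision give a fibre sequence
\[
\bigoplus_{x\in W}K(\mathcal{O}_{S,x}\on x)\longrightarrow K(S\on p)\longrightarrow K(S\setminus W\on p).
\]
The last term is bounded modulo $p$ by Lemma~\ref{lem:devissage}.
Apply Proposition~\ref{prop:isolated} to the first term, using $(\Lambda,V)=(\bbF_p,\sphere/p)$ for the second assertion.
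\end{proof}

\begin{example}[Orders and group rings]
Let $A$ be an order in a number field which is not maximal at $p$, or the integral group ring of a finite abelian group of order divisible by $p$.
Then $A$ has a nonempty finite set of singular maximal ideals above $p$.
Hence $K_n(A;\bbZ/p)\to K_n(A[1/p];\bbZ/p)$ is not bijective for infinitely many $n$, and infinitely many of the groups $NK_n(A;\bbZ/p)$ are nonzero.
\end{example}

\subsection{Mapping tori}

For a space $Z$, let $\Perf(A)_Z$ be the colimit of the constant $Z$-shaped diagram with value $\Perf(A)$.
A self-map $\alpha$ of $Z$ induces an endofunctor of this category.
Kirstein--Kremer \cite{KK24} split off the twisted Nil-term $NK_\alpha(\Perf(A)_Z)$ from the $K$-theory of its mapping torus.

\begin{prop}
Let $A$ be a noetherian ring with $A/p$ $F$-finite which is singular at some prime containing $p$.
For every connected space $Z$ and every self-map $\alpha$ of $Z$, the spectrum $NK_\alpha(\Perf(A)_Z)/p$ is not bounded.
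\end{prop}

\begin{proof}
Up to homotopy, $\alpha$ fixes a point.
The maps $*\to Z\to *$ then exhibit $(\Perf(A),\mathrm{id})$ as a retract of $(\Perf(A)_Z,\alpha)$.
By naturality, $NK(A)$ is a retract of $NK_\alpha(\Perf(A)_Z)$, and Theorem~\ref{thm:A} applies.
\end{proof}

Taking $Z=BG$, we see that no group $G$ with an endomorphism has twisted Nil-terms over such a ring which vanish in all large degrees.

\end{document}
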